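\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\su}{\mathsf u}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\allowdisplaybreaks

\begin{document}

\title[Implosion with temperature-dependent coefficients]{Finite-time implosion
for the 3D full compressible Navier--Stokes equations with temperature-dependent
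viscosities and heat conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem in $\mathbb R^3$ for the full compressible
Navier--Stokes equations of an ideal gas whose transport coefficients grow at
most like $\theta^\nu$. For every adiabatic exponent $1<\gamma<5/3$ and every
$0\le\nu<\frac14(\sqrt{2/(\gamma-1)}-1)^2$, we construct smooth data with
positive density and temperature whose solution implodes in finite time. The
Prandtl number is arbitrary and the specific heat may depend on $\theta$. The
result covers Sutherland's law and the hard-sphere law for all gases with at
least six degrees of freedom, including vibrationally excited air. For
power-law coefficients we also obtain implosion with far-field vacuum and
uniformly bounded entropy. No exponent $\gamma$ in the range is excluded,
because the underlying Euler profiles are constructed by a complex-analytic
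argument that needs no non-degeneracy condition and no numerical computation.
\end{abstract}
\maketitle

\section{Introduction}

A viscous, heat-conducting ideal gas in $\mathbb R^3$ is governed by the full
compressible Navier--Stokes equations
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=\dv\mathbb T,\\
&\rho\,c_v(\theta)(\theta_t+u\cdot\nabla\theta)+P\dv u
 =\dv(\kappa(\theta)\nabla\theta)+\mathbb T:\nabla u .
\end{aligned}\right.
\end{equation}
Here $\rho$, $u$, $\theta$ are the density, velocity and absolute temperature,
$c_v$ is the specific heat, and
\[
P=R\rho\theta,\qquad
\mathbb T=\mu(\theta)\big(\nabla u+(\nabla u)^\top\big)
+\lambda(\theta)\dv u\,\mathbb I_3 .
\]
For a polytropic gas $c_v=R/(\gamma-1)$ is constant and the entropy is
$S=c_v\log\theta-R\log\rho$. Kinetic theory \cite{CC} leads to the power laws
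\begin{equation}\label{CE}
\mu=\alpha\theta^\nu,\quad\lambda=\beta\theta^\nu,\quad\kappa=\hbar\theta^\nu,
\qquad\alpha>0,\quad 2\alpha+3\beta\ge0,\quad\hbar>0,
\end{equation}
with $\nu=\frac12$ for hard spheres and $\nu=1$ for Maxwellian molecules, and
to Sutherland's law $\mu=\alpha\theta^{3/2}/(\theta+\theta_S)$.

Away from vacuum, smooth solutions exist for a short time \cite{Nash,Ka}, and
for all time if the data are close to equilibrium \cite{MN}. With vacuum and
constant coefficients, local solutions were obtained by Cho--Kim \cite{CK} and
global solutions of small energy by Huang--Li \cite{HL}. Under \eqref{CE} the
dissipation degenerates at a vacuum with bounded entropy. In that setting
Duan--Xin--Zhu \cite{DXZ1,DXZ2} constructed local regular solutions with
far-field vacuum in $\mathbb R^3$, and Cao--Jiang \cite{CJ} did so in
$\mathbb R^2$. These results leave open whether large smooth solutions can be
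continued for all time. One might expect so, since compression heats the gas
and thereby increases $\mu$ and $\kappa$.

The known singularities concern simpler models. Xin \cite{Xin} proved breakdown
for compactly supported density and $\kappa=0$.
Merle--Rapha\"el--Rodnianski--Szeftel \cite{M1,M2} constructed smooth
self-similar implosions of the isentropic Euler equations and used them to prove
blow-up for barotropic flow with constant viscosities. Their profiles require a
non-degeneracy condition, which may fail on a countable set of exponents
$\gamma$. Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG} found one profile
for each $\gamma$, and for $\gamma=7/5$ a sequence of profiles with nearly
maximal similarity exponent. Shao--Wang--Wei--Zhang \cite{SWWZ} obtained such a
sequence for $\gamma=5/3$. Non-radial solutions are treated in \cite{CGSS}, and
non-isentropic Euler flows in \cite{CSV,LZ}.

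Two recent papers are closest to this one. Chen--Liu--Zhu \cite{CLZ} proved
implosion for barotropic flow with viscosities $\rho^\delta$,
$\delta<\delta^*(\gamma)$. Gu--Huang \cite{GH} proved implosion for \eqref{NS}
with constant $c_v,\mu,\lambda,\kappa$. Both consider $\gamma<1+2/\sqrt3$, and
both inherit the exceptional set of \cite{M1}. Here we prove implosion for the
full system with temperature-dependent coefficients, and we remove the
exceptional set for $1<\gamma<5/3$. The second point is needed to apply the
result to a given gas, for example one with $\gamma=4/3$ or $9/7$.

Throughout, $\ell=2/(\gamma-1)$ is the number of degrees of freedom of a
molecule at high temperature. We assume that $c_v,\mu,\lambda,\kappa$ are smooth
on $(0,\infty)$ and that, for some $\varepsilon_0>0$ and all $j\ge0$,
\begin{equation}\label{H}
\begin{gathered}
c_v\ge C^{-1},\qquad
\big|(\theta\partial_\theta)^j(c_v-\tfrac{\ell}{2}R)\big|
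\le C_j(1+\theta)^{-\varepsilon_0},\\
0<\mu\le C(1+\theta)^\nu,\qquad 2\mu+3\lambda\ge0,\qquad\kappa\ge C^{-1}\mu,
\qquad|(\theta\partial_\theta)^j(\mu,\lambda,\kappa)|\le C_j\mu .
\end{gathered}
\end{equation}
We write $|f|_\infty=\|f\|_{L^\infty(\mathbb R^3)}$ and
$\langle x\rangle=(1+|x|^2)^{1/2}$, and $f\simeq g$ means $C^{-1}g\le f\le Cg$.
A vector field is radial if it has the form $f(|x|)x/|x|$.

\begin{definition}\label{def1}
A classical solution of \eqref{NS} on $[0,T)\times\mathbb R^3$ with
$\rho,\theta>0$ \emph{implodes at time $T$ with exponent $a>0$} if it is bounded
on $[0,T)\times\{|x|\ge1\}$, if $|u(t)|_\infty\simeq(T-t)^{-a/(1+a)}$, and if
\[
\rho\simeq\big((T-t)^{\frac1{1+a}}+|x|\big)^{-\ell a},\qquad
\theta\simeq\big((T-t)^{\frac1{1+a}}+|x|\big)^{-2a}\qquad\text{for }|x|\le1 .
\]
\end{definition}

\begin{theorem}\label{th1}
Assume \eqref{H} and
\begin{equation}\label{range}
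1<\gamma<\tfrac53,\qquad 0\le\nu<\nu_*(\gamma):=\tfrac14\big(\sqrt\ell-1\big)^2 .
\end{equation}
Let $\rho_\infty,\theta_\infty>0$. Then there are radial data with
\[
\rho_0>0,\qquad\theta_0>0,\qquad
(\rho_0-\rho_\infty,\,u_0,\,\theta_0-\theta_\infty)\in C_c^\infty(\mathbb R^3),
\]
whose smooth solution of \eqref{NS} implodes in finite time. The exponent can be
any member of an infinite sequence increasing to $a_*=2/(1+\sqrt\ell)^2$.
\end{theorem}

\begin{theorem}\label{th2}
Let the gas be polytropic and assume \eqref{CE} and \eqref{range}. Put
$\delta=(\gamma-1)\nu$, and let $0<m<2/(1-\delta)$, $\bar S\in\mathbb R$ and
$\epsilon>0$. Then there is a radial classical solution of \eqref{NS} with
$C^\infty$ data which implodes at a finite time $T$ and satisfies
\[
\rho\simeq|x|^{-m}\ \text{ for }|x|\ge1,\qquad
(\rho,u,S)\to(0,0,\bar S)\ \text{ as }|x|\to\infty,\qquad
\sup_{0\le t<T}|S(t)-\bar S|_\infty\le\epsilon .
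\]
\end{theorem}

\begin{remark}
For $\nu=\frac12$, condition \eqref{range} reads $\ell>3+2\sqrt2\approx5.83$.
Thus Theorem \ref{th1} applies, with Sutherland's law or the hard-sphere law and
any Prandtl number, to rigid nonlinear molecules ($\ell=6$, $\gamma=4/3$). It
also applies to the usual model of non-reacting air with vibrational excitation,
\[
\frac{c_v(\theta)}R=\frac52+
\Big(\frac{\theta_v/2\theta}{\sinh(\theta_v/2\theta)}\Big)^2,\qquad
\mu=\frac{\alpha\theta^{3/2}}{\theta+\theta_S},\qquad
\lambda=-\frac23\mu,\qquad\kappa=\frac{(c_v+R)\mu}{\mathrm{Pr}},
\]
for which $\ell=7$. Every exponent $\nu$ is allowed once $\gamma$ is close
enough to $1$.
\end{remark}

\begin{remark}\label{sharp}
At the length scale $\varrho=(T-t)^{1/(1+a)}$, the Knudsen number
$\mu/(\rho\sqrt\theta\,\varrho)$ of a gas obeying \eqref{CE} has size
$\varrho^{(\ell+1-2\nu)a-1}$. It tends to zero exactly when
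\begin{equation}\label{sub}
(\ell+1-2\nu)\,a>1 .
\end{equation}
Smooth radial isentropic Euler profiles have $a\le a_*$ (see \S\ref{s41}), and
$(\ell+1-2\nu)a_*>1$ is equivalent to $\nu<\nu_*$. So $\nu_*$ is the exact
threshold for implosions of this kind. It agrees with the barotropic threshold
of \cite{CLZ}, since $(\gamma-1)\nu_*=\delta^*(\gamma)$.
\end{remark}

\begin{remark}
We make no claim for $\nu\ge\nu_*$. In particular, monatomic hard spheres and
the polytropic case $\gamma=7/5$, $\nu=1/2$ are not covered. In the planar
setting of \cite{CJ} the bound on $a$ becomes $(1+\sqrt\ell)^{-2}$, which is
incompatible with \eqref{sub}. Our data are selected by adjusting finitely many
parameters, and we do not claim stability; compare \cite{CRS}.
\end{remark}

Section 2 collects standard facts. Section 3 reformulates the problem and
explains the strategy. The profiles are constructed in \S4, the linearized
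problem is studied in \S5, and the nonlinear estimates are proved in \S6.
Theorems \ref{th1} and \ref{th2} are proved in \S7.

\section{Preliminaries}

Put $\nabla_*^j=\jy^j\nabla^j$. Let $H^k_\iota$ be the space with norm
\[
\|f\|_{k,\iota}^2=\sum_{j\le k}\int_{\mathbb R^3}|\nabla_*^jf|^2\,
\jy^{-2\iota-3}\,\mathrm dy .
\]
The first lemma follows from the usual Sobolev inequalities on the unit ball and
on dyadic annuli rescaled to unit size.

\begin{lemma}\label{sob}
For $\iota\ge0$, $k\ge2$ and $\epsilon>0$,
\begin{gather*}
|\nabla_*^jf|\le C\jy^\iota\|f\|_{j+2,\iota},\qquad
\|fg\|_{k,\iota}\le C\|f\|_{k,0}\|g\|_{k,\iota},\\
\|f\|_{k-1,\iota}\le\epsilon\|\nabla_*^kf\|_{0,\iota}+C_\epsilon\|f\|_{0,\iota}.
\end{gather*}
Functions in $H^2_0$ tend to zero at infinity, and $H^1_\iota$ embeds compactly
in $H^0_{\iota'}$ if $\iota'>\iota$.
\end{lemma}

The second is the spectral decomposition of quasi-compact semigroups.

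\begin{lemma}[{\cite[Chapter V, \S3]{EN}}]\label{semi}
Let $\cL$ generate a $C_0$-semigroup on a Hilbert space, and let
$\cL-\mathcal K+\frac12$ be dissipative for some compact operator $\mathcal K$.
Then there are $\varepsilon_1>0$ and a finite-rank projection $\Pi$ commuting
with $e^{s\cL}$ such that $\|e^{s\cL}(1-\Pi)\|\le Ce^{-\varepsilon_1s}$ for
$s\ge0$, and all eigenvalues of $\cL$ on the range of $\Pi$ have nonnegative
real part.
\end{lemma}

The third is the classical local theory away from vacuum \cite{Ka,MN}. The
statements on decay and continuation follow from the same energy estimates, with
polynomial weights in the case of decay.

\begin{lemma}\label{lwp}
Assume \eqref{H}. Let $\rho_0,\theta_0>0$, and let $(\rho_0,u_0,\theta_0)$ differ
from a constant state $(\rho_\infty,0,\theta_\infty)$,
$\rho_\infty,\theta_\infty>0$, by a $C_c^\infty$ function. Then \eqref{NS} has a
unique maximal smooth solution with $\rho,\theta>0$ that differs from this state
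by a Schwartz function. It depends continuously on the data, and it is radial if
the data are. It can be continued as long as $(\log\rho,u,\log\theta)$ is
bounded in $W^{6,\infty}$.
\end{lemma}

The last two lemmas are used for the profiles. Let
$\mathcal S=\{\zeta\in\mathbb C:|\im\zeta|\le-\re\zeta\}$.

\begin{lemma}\label{blaschke}
Let $\Gamma\not\equiv0$ be bounded and holomorphic on $\{\re K>K_0\}$, $K_0>0$.
Then the number of its zeros in $[K_0+1,K]$ is $o(K)$ as $K\to\infty$.
\end{lemma}

\begin{proof}
By the Blaschke condition \cite[Chapter II]{Ga}, these zeros satisfy
$\sum1/K_i<\infty$.
\end{proof}

\begin{lemma}\label{sector}
Let $\varkappa,d>0$, and let $\mathcal S'\subset\zeta_0+\mathcal S$ be a closed
convex set containing $\zeta_0$. Suppose $f$ is holomorphic near
$\mathcal S'\times\{|n|\le d\}$ and $|f|\le\varkappa d/2$ on this set. Then a
solution of $n'=\varkappa n+f(\zeta,n)$ with $|n(\zeta_0)|<d$ extends
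holomorphically to $\mathcal S'$, with $|n|<d$.
\end{lemma}

\begin{proof}
Solve along the rays $\zeta=\zeta_0-\tau e^{i\vartheta}$, $|\vartheta|\le\pi/4$.
Where $|n|=d$ we have
$\frac12\partial_\tau|n|^2\le-\varkappa d^2(\cos\vartheta-\frac12)<0$, so $n$
stays in the open disc.
\end{proof}

\section{Reformulation and main strategy}

\subsection{Reformulation}
Replacing $\theta$ by $R\theta$, we take $R=1$. For $a>0$ define $(s,y)$ by
\[
T-t=\frac{e^{-(1+a)s}}{1+a},\qquad y=e^sx,\qquad\text{so that}\qquad
\partial_0:=\partial_s+y\cdot\nabla=e^{-(1+a)s}\partial_t .
\]
From now on $\nabla=\nabla_y$, and $t=0$ corresponds to $s=s_0\ge0$. For a
positive weight $w(s,y)$, we write $g\in\cO(w)$ if
$|\nabla^jg|\le C_jw\jy^{-j}$ for all $j$, uniformly in $s$. If $g$ also depends
on an unknown $Z$, we require this of all its $Z$-derivatives, uniformly for
bounded $Z$.

The fields $u_E=e^{as}U(r)y/r$ and $\theta_E=e^{2as}W(r)^2/\gamma$, where
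$r=|y|$, together with a density proportional to $\theta_E^{\ell/2}$, solve the
polytropic Euler equations if and only if
\begin{equation}\label{prof}
aU+VU'+\ell WW'=0,\qquad\ell(aW+VW')+W\Big(U'+\frac{2U}r\Big)=0,\qquad V:=r+U .
\end{equation}

\begin{definition}\label{adm}
A solution of \eqref{prof} is an \emph{admissible profile} if
\begin{enumerate}
\item $U(r)y/r$ and $W(r)$ are smooth on $\mathbb R^3$ and belong to
$\cO(\jy^{-a})$, and $W\simeq\jy^{-a}$;
\item there is $r_s>0$ such that $(V/W)'>0$ on $[0,r_s]$ and $V>W$ on
$(r_s,\infty)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thprof}
For every $\ell>3$, admissible profiles exist for a sequence of exponents $a$
increasing to $a_*$.
\end{theorem}

We join such a profile to a far field. Let $\hat\theta(x)>0$ be smooth, radial
and constant for large $|x|$, and suppose that
\begin{equation}\label{far}
\hat\theta\le C,\quad\hat\theta(0)\ge C^{-1},\quad
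|\nabla_x^j\log\hat\theta|\le C_j\langle x\rangle^{-j}\ (j\ge1),\quad
\mu(\hat\theta)\hat\theta^{-\ell/2}\le C\langle x\rangle^{2-\varepsilon_0}.
\end{equation}
Fix $\rho_*>0$ and a radial cut-off $\chi(x)$ equal to $1$ for $|x|\le1$ and to
$0$ for $|x|\ge2$. Set
\[
\bar u=\chi u_E,\qquad\bar\theta=\theta_E^{\chi}\,\hat\theta^{1-\chi},\qquad
\bar\rho=\rho_*\bar\theta^{\ell/2},
\]
and introduce the unknown $Z=(p,v,q)$ by
\begin{equation}\label{unk}
\rho=\bar\rho\,e^p,\qquad u=\bar u+\bar\theta^{1/2}v,\qquad
\theta=\bar\theta\,e^q .
\end{equation}
With the notation
\begin{gather*}
\su=e^{-as}\bar u,\qquad\sfc=e^{-as}\bar\theta^{1/2},\qquad
D=\partial_0+(\su+\sfc v)\cdot\nabla,\\
\omega=\tfrac12(\partial_0+\su\cdot\nabla)\log\bar\theta,\qquad
\mathsf f=\bar\theta^{-1/2}(\partial_0+\su\cdot\nabla)\bar u,\qquad
\Omega=\omega+v\cdot\nabla\sfc,
\end{gather*}
system \eqref{NS} becomes
\begin{equation}\label{Z}
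\left\{\begin{aligned}
&Dp+\ell\Omega+\dv(\su+\sfc v)=0,\\
&Dv+\Omega v+v\cdot\nabla\su+\mathsf f
 +e^q\big(\sfc\nabla(p+q)+(\ell+2)\nabla\sfc\big)=\cV_1,\\
&Dq+2\Omega+c_v(\theta)^{-1}\dv(\su+\sfc v)=\cV_2,
\end{aligned}\right.
\end{equation}
where
\begin{equation}\label{V}
\cV_1=e^{-(1+a)s}\frac{\dv_x\mathbb T}{\rho\,\bar\theta^{1/2}},\qquad
\cV_2=e^{-(1+a)s}\frac{\dv_x(\kappa\nabla_x\theta)+\mathbb T:\nabla_xu}
{c_v\rho\theta}.
\end{equation}

\begin{theorem}\label{thZ}
Assume \eqref{H} and \eqref{far}, and let $(U,W)$ be an admissible profile whose
exponent satisfies \eqref{sub}. There are an integer $k\ge10$, constants
$\varsigma,C,s_*>0$ and a finite-dimensional space $\mathcal Y\subset C_c^\infty$
such that, for every $s_0\ge s_*$, system \eqref{Z} has a smooth radial solution
on $[s_0,\infty)$ with $Z(s_0)\in\mathcal Y$ and
\begin{equation}\label{bounds}
\|Z(s)\|_{k-2,1/2}\le Ce^{-\varsigma s},\qquad
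\|Z(s)\|_{k,0}^2\le Ce^{-\varsigma s_0}.
\end{equation}
Moreover $k,\varsigma,C,s_*,\mathcal Y$ depend on $\hat\theta$ only through the
constants in \eqref{far}.
\end{theorem}

\subsection{Main strategy}
The solution of \eqref{prof} that is regular at the origin reaches a sonic point
$V=W$, where in general it has finite smoothness. As $a\to a_*$ this point merges
with a second singular point in a saddle-node bifurcation. In \cite{M1} smooth
solutions are found through the asymptotics of Taylor coefficients, provided a
certain constant does not vanish; see also \cite{KS}.

We instead continue the solution around the sonic point in the complex domain and
compare it with the orbit joining the two singular points. Complex time is a
standard tool for unfoldings of saddle-nodes \cite{RT}. The difference of the two
solutions has the form $\Gamma(K)e^{I(K)}$, where $K\simeq(a_*-a)^{-1/2}$ and the
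phase $\im I$ grows linearly. Whenever this difference is real and negative, we
obtain an admissible profile. The amplitude $\Gamma$ may tend to zero, but it is
bounded and holomorphic in a half-plane, and a computation at one resonance shows
that $\Gamma\not\equiv0$. By Lemma \ref{blaschke}, $\Gamma$ cannot turn fast
enough to cancel the phase.

Theorem \ref{thZ} follows the scheme of \cite{M2}: high-order energy estimates,
a finite-dimensional unstable space, and Brouwer's theorem. As in \cite{CCSV}, we
work in global weighted spaces with a weight adapted to the profile. In the
relative unknowns \eqref{unk}, all errors caused by $c_v,\mu,\lambda,\kappa$ and
the far field fall into one symbol class. This makes the estimates uniform as the
far-field density tends to zero.

\section{Self-similar profiles}

In this section $\ell>3$, $\sigma=1+1/\ell$ and $b=3-\ell a$. For $a\le a_*$ we
have $b>1$.

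\subsection{The phase plane}\label{s41}
Introduce
\[
\eta=\frac rV,\qquad X=\frac{W^2}{V^2}-1,\qquad N=\frac{\ell rW'}W,
\]
and put
\[
A=b\eta-2,\qquad Q=a\eta^2+(1-a)\eta-A,\qquad B=1-A+N,\qquad z=\sigma N-A .
\]
The second equation of \eqref{prof} says $rV'/V=A-N$, and then the first says
$XN=Q$. Hence, where $V,W>0$, \eqref{prof} is equivalent to
\begin{equation}\label{ode}
r\eta'=\eta B,\qquad rX'=2(1+X)z,\qquad XN=Q(\eta).
\end{equation}
In a time variable with $\dot r=rX$ this is the polynomial system
\begin{equation}\label{plane}
\dot\eta=\eta\big(Q-(A-1)X\big),\qquad\dot X=2(1+X)(\sigma Q-AX).
\end{equation}
Where $B,N\ne0$, we may use $\eta$ as the variable and substitute $X=Q/N$. With
$Q'=\mathrm dQ/\mathrm d\eta$ this gives
\begin{equation}\label{Neq}
Q\frac{\mathrm dN}{\mathrm d\eta}=F:=\frac{N\Phi}{\eta B},\qquad
\Phi(\eta,N,a):=Q'\eta B-2(N+Q)z .
\end{equation}

Writing $\eta=1+M$, we find
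\[
Q=a(1+M)(M+\ell)-2M .
\]
The function $2M/((1+M)(M+\ell))$ increases on $(-1,\sqrt\ell]$ to its maximum
$a_*$. Every $C^1$ profile with $W>0$ that decays at infinity has a point where
$X=0$, and there $Q=0$. This proves the bound $a\le a_*$ in Remark \ref{sharp}.
(In two dimensions the term $2M$ is replaced by $M$.)

For $0<a\le a_*$, let $\eta_-\le\eta_+$ be the roots of $Q$. As $a$ increases,
$\eta_-$ increases from $1$ to $\eta_*=1+\sqrt\ell$, where the roots merge. At a
root $A=\eta(1+aM)$. Therefore
\begin{equation}\label{Abound}
1<A(\eta_-)\le A_*:=\frac{\ell+4\sqrt\ell+1}{1+\sqrt\ell}<\ell+1 ,
\end{equation}
the last inequality being equivalent to $\ell>3$. In particular the point
$\eta_0=3/b$, at which $A=1$, lies to the left of $\eta_-$.

\subsection{From the origin to the sonic point}

\begin{lemma}\label{inner}
For $0<a\le a_*$ there is a solution of \eqref{prof}, smooth near $y=0$ and with
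$W(0)>0$, along which $\eta$ increases from $\eta_0$ to $\eta_-$. On it
$N=N_a(\eta)$ satisfies
\begin{equation}\label{trap}
A-1<N_a<A/\sigma,\qquad\text{that is,}\qquad B>0,\quad z<0 .
\end{equation}
The function $N_a(\eta)$ is analytic in $(\eta,a)$ near every point with
$\eta_0<\eta<\eta_-$ and $0<a\le a_*$. As $\eta\to\eta_-$ it tends to the unique
zero $N_-$ of $\Phi(\eta_-,\cdot,a)$ in $(A-1,A/\sigma]$. At this zero
$\Phi_N<0$, and $N_-=A/\sigma$ exactly when $a=a_*$.
\end{lemma}

\begin{proof}
With $Y=1/(1+X)=V^2/W^2$, system \eqref{ode} reads
\[
r\eta'=\eta B,\qquad rY'=-2Yz,\qquad N=\frac{QY}{1-Y}.
\]
The point $(\eta_0,0)$ is a saddle with eigenvalues $-3$ and $2$, and its unstable
direction is $5(\eta-\eta_0)=\eta_0Q(\eta_0)Y$. The unstable manifold is analytic,
also in $a$. On its branch $Y>0$, both $\eta$ and $Y$ are analytic functions of
$r^2$ with positive derivative at $0$. So $V=r/\eta$ and $W=V/\sqrt Y$ define a
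solution that is smooth near $y=0$. For small $r>0$ it lies in the region
\[
\eta_0<\eta<\eta_-,\qquad\frac{\sigma Q}A<X<\frac Q{A-1},
\]
whose two boundary curves meet only at $(\eta_-,0)$, by \eqref{Abound}.

In this region $\dot\eta>0>\dot X$. On the upper curve $\dot\eta=0>\dot X$. On the
lower curve $\dot X=0<\dot\eta$, and $\sigma Q/A$ is strictly decreasing. Hence the
region is forward invariant for \eqref{plane}, and the orbit tends to
$(\eta_-,0)$. This gives \eqref{trap} and the analyticity.

The function $\Phi(\eta_-,N,a)$ is a concave quadratic in $N$. It is positive at
$N=A-1$, and at $N=A/\sigma$ it equals $Q'\eta B\le0$, with equality only for
$a=a_*$. This proves the assertions about $N_-$. Fix $\epsilon>0$. For $\eta$ near
$\eta_-$ and $N$ in the range \eqref{trap}, we have $F\ge c_\epsilon>0$ if
$N\le N_--\epsilon$, and $F\le-c_\epsilon$ if $N\ge N_-+\epsilon$. Since
$\int^{\eta_-}\mathrm d\eta/Q=\infty$, equation \eqref{Neq} forces $N_a\to N_-$.
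\end{proof}

Let $\mathcal G$ be the set of $a\in(0,a_*)$ for which $N_a$ extends analytically
across $\eta_-$.

\begin{lemma}\label{thin}
The set $\mathcal G$ contains no open interval.
\end{lemma}

\begin{proof}
First we show $\mathcal G\ne(0,a_*)$. At $(\eta_-,N_-)$ we have $Q'\eta B=2Nz$, so
\[
\varkappa(a):=\frac{F_N}{Q'}=\frac{\Phi_N}{2z}>0 .
\]
As $a\to a_*$, we have $z\to0$ and $\Phi_N\to-2A_*$, so $\varkappa\to\infty$. As
$a\to0$, we have $(\eta_-,A,Q')\to(1,1,-2)$ and
$\Phi(\eta_-,N,a)\to-2\sigma N^2$. Thus $N_-\to0$, $\Phi_N\to0$, $z\to-1$, and
$\varkappa\to0$. Choose $a$ with $\varkappa(a)=1$. If $a\in\mathcal G$, then
differentiating \eqref{Neq} at $\eta_-$ gives $\Phi_\eta=0$. But $b\eta=A+2$, and
so at $(\eta_-,N_-)$
\[
\Phi_\eta=2a\eta B+2bN-Q'(b\eta-B+2z)=2a\eta B+2bN-Q'\big(1+(2\sigma-1)N\big)>0 .
\]
Hence $a\notin\mathcal G$.

Next, near any $a_0\in(0,a_*)$, the set $\mathcal G$ is the zero set of a
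real-analytic function. Indeed, put $\eta=\eta_--e^\zeta$ and $n=N_a-N_-$. Then
\eqref{Neq} becomes
\[
\frac{\mathrm dn}{\mathrm d\zeta}=\frac F{a(\eta-\eta_+)}
=\varkappa n+O(|n|^2+|e^\zeta|).
\]
Take $d$ small and then $\zeta_0$ real and very negative. By Lemmas \ref{inner}
and \ref{sector}, for $a$ near $a_0$ the solution $n$ extends boundedly to
$\zeta_0+\mathcal S$ and depends analytically on $a$. The equation has real
coefficients on the lines $\im\zeta=\pm\pi$, and
$n(\bar\zeta)=\overline{n(\zeta)}$. If $n(\zeta_0-\pi+i\pi)$ is real, then $n$ takes
the same real values on these two lines. It is then a bounded single-valued
holomorphic function of $e^\zeta$ in a punctured disc, so $a\in\mathcal G$.
Conversely, if $a\in\mathcal G$ then $n$ is real on these lines. Thus
$\mathcal G$ is locally given by $\im n(\zeta_0-\pi+i\pi)=0$.

It follows that the interior of $\mathcal G$ is closed in $(0,a_*)$. Since it is
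not the whole interval, it is empty.
\end{proof}

\subsection{Crossing the sonic point}

\begin{lemma}\label{cross}
There is a sequence of exponents $a\in\mathcal G$ increasing to $a_*$ with the
following property. Equation \eqref{Neq} has a solution $N^1$ on $(\eta_-,\eta_+)$
with $B>0$, bounded above and below by positive constants independent of $a$, and
the analytic extension of $N_a$ satisfies $N_a<N^1$ just to the right of $\eta_-$.
\end{lemma}

\begin{proof}
\emph{Step 1: normal form.}
Let $N_*=A_*/\sigma$. At $(\eta_*,N_*,a_*)$ we have $B=1-A_*/(\ell+1)>0$. So $F$ is
holomorphic near this point, vanishes there, and satisfies
$\Lambda:=-F_N=2\sigma N_*^2/(\eta_*B)>0$. Let $\eta_c(a)$ be the zero of $Q'$,
and put
\[
n=N-N_*,\qquad\xi=\frac{a(\eta_c-\eta)}\Lambda,\qquad
K^{-2}=-\frac{aQ(\eta_c)}{\Lambda^2}.
\]
Since $\partial_aQ>0$ at $\eta_*$, the exponent $a$ is a holomorphic function of
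$K^{-2}$ near $0$. Large real $K>0$ correspond to $a<a_*$, and then $\eta_\mp$
correspond to $\xi=\pm1/K$. Equation \eqref{Neq} becomes
\[
(\xi^2-K^{-2})\frac{\mathrm dn}{\mathrm d\xi}=n+f(\xi,n,K^{-2}),
\]
where $f$ is holomorphic, real for real arguments, and $f=f_n=0$ at the origin.
Choose $d$ and then $d_1$ so small that
\begin{equation}\label{fsmall}
|f|\le d/4,\qquad|f_n|\le1/4\qquad\text{for }|n|\le d,\ \ |\xi|\le d_1,\ \
|K|^{-1}\le d_1,
\end{equation}
and that $B>0$ and $N\ge N_*/2$ at the real points of this set. The substitution
$\xi=-K^{-1}\coth(\zeta/K)$ satisfies
$\mathrm d\xi/\mathrm d\zeta=\xi^2-K^{-2}$, and gives
\begin{equation}\label{zeta}
\frac{\mathrm dn}{\mathrm d\zeta}=n+f(\xi(\zeta),n,K^{-2}).
\end{equation}
We have $|\xi|\le C\big(|K|^{-1}+\operatorname{dist}(\zeta,i\pi K\mathbb Z)^{-1}\big)$.
Fix $L\ge1/d_1$ so large that $|\xi|\le d_1$ whenever $|K|\ge L$ and this distance
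is at least $L$. By Lemma \ref{inner} we may also require $|N_{a_*}-N_*|<d$ at
$\xi=1/L$.

\emph{Step 2: two solutions.}
Let $n^0$ be the solution of \eqref{zeta} given by $N_a$. Its value at $\zeta=-L$,
where $\xi=K^{-1}\coth(L/K)$, is a holomorphic function of $K^{-2}$ near $0$. So
there is $K_0\ge L$ such that $|n^0(-L)|<d$ for $\re K>K_0$. For these $K$, the
nonzero points of $i\pi K\mathbb Z$ have imaginary part larger than $2L$ in
modulus. Hence \eqref{fsmall} applies on the line $\im\zeta=L$ and on the segment
from $-L$ to $\zeta_1:=-2L+iL$. By Lemma \ref{sector}, $n^0(\zeta_1)$ is well
defined, holomorphic in $K$, and bounded by $d$.

On the line $\im\zeta=L$, define a second solution of \eqref{zeta} by
\begin{equation}\label{n1}
n^1(\zeta)=-\int_0^\infty e^{-\tau}
f\big(\xi(\zeta+\tau),n^1(\zeta+\tau),K^{-2}\big)\,\mathrm d\tau .
\end{equation}
By \eqref{fsmall} the right side is a contraction on continuous functions bounded
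by $d$. Its iterates are holomorphic in $K$ and converge uniformly. Therefore
\[
\Gamma(K):=n^0(\zeta_1)-n^1(\zeta_1)
\]
is bounded and holomorphic on $\{\re K>K_0\}$.

\emph{Step 3: real $K$.}
For real $K>K_0$, formula \eqref{n1} defines a holomorphic solution on the strip
$L\le\im\zeta\le\pi K/2$. On the upper edge, $\xi=-K^{-1}\tanh(\re\zeta/K)$ runs
through $(-1/K,1/K)$ and $n^1$ is real. This defines $N^1=N_*+n^1$ on
$(\eta_-,\eta_+)$.

By Lemma \ref{sector}, $n^0$ extends to
$(-L+\mathcal S)\cap\{|\im\zeta|\le\pi K/2\}$ with $|n^0|<d$. Let
$\zeta_2=-L+(-1+i)\pi K/2$ be the upper corner of this set. If $n^0(\zeta_2)$ is
real, then $n^0$ takes the same real values on both horizontal edges. It is then
a bounded holomorphic function of
\[
e^{2\zeta/K}=\frac{\xi-1/K}{\xi+1/K}
\]
in a punctured disc, so $a\in\mathcal G$. If moreover $n^0(\zeta_2)<n^1(\zeta_2)$,
then $N_a<N^1$ just to the right of $\eta_-$, by uniqueness for \eqref{zeta}. It
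thus suffices to find arbitrarily large $K$ for which $(n^0-n^1)(\zeta_2)$ is real
and negative.

On the segment from $\zeta_1$ to $\zeta_2$ we have $(n^0-n^1)'=(1+g)(n^0-n^1)$,
where $g$ is the mean of $f_n$ over the segment $[n^1,n^0]$, so $|g|\le1/4$. With
$I(K)=\int_{\zeta_1}^{\zeta_2}(1+g)\,\mathrm d\zeta$, which is continuous in $K$,
we get
\begin{equation}\label{wind}
(n^0-n^1)(\zeta_2)=\Gamma(K)e^{I(K)},\qquad
\im I(K)\ge\Big(1-\frac{\sqrt2}4\Big)\Big(\frac{\pi K}2-L\Big).
\end{equation}

\emph{Step 4: winding.}
If $\Gamma\equiv0$, then Step 3 puts every $a$ near $a_*$ in $\mathcal G$, contrary
to Lemma \ref{thin}. So one of the bounded holomorphic functions
$\Gamma(K)\pm\overline{\Gamma(\bar K)}$ is not identically zero. Fix
$K_1\ge K_0+1$. By Lemma \ref{blaschke}, the zeros of that function divide
$[K_1,K]$ into $o(K)$ intervals. Inside each interval either $\re\Gamma$ or
$\im\Gamma$ has a fixed sign, so $\Gamma$ has a continuous argument with
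oscillation at most $\pi$.

Suppose $\Gamma e^I$ is never real and negative on $[K_1,\infty)$. Then inside each
interval $\arg\Gamma+\im I$ has oscillation at most $2\pi$, and $\im I$ has
oscillation at most $3\pi$. Since $I$ is continuous, $\im I(K)=o(K)$. This
contradicts \eqref{wind}.
\end{proof}

\subsection{Proof of Theorem \ref{thprof}}
Take $a$ from Lemma \ref{cross}, so close to $a_*$ that $A(\eta_+)<\ell+1$ and
$X^1:=Q/N^1>-1$ on $(\eta_-,\eta_+)$. The equation $r\eta'=\eta B$ is analytic near
$\eta_-$, with $B>0$. So the solution of Lemma \ref{inner} reaches $\eta_-$ at a
finite radius $r_s$ and continues analytically past it. We have $z<0$ on $(0,r_s]$
and $Y\simeq r^2$ near $0$. Hence $V/W=\sqrt Y$ has positive derivative on
$[0,r_s]$.

Let $\mathscr D$ be the open region bounded by the lines $\eta=0$, $\eta=\eta_+$
and $X=-1$, and from above by the segment $\{X=0,\ 0\le\eta\le\eta_-\}$ followed by
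the graph of $X^1$. Just after $r_s$ we have $Q<0$ and $0<N_a<N^1$, so the orbit
lies in $\mathscr D$. There $X<0$, and increasing $r$ corresponds to the
\emph{reversed} flow of \eqref{plane}. The rest of the argument refers to this
flow.

The lines $\eta=0$, $X=-1$ and the graph of $X^1$ are invariant. The vector field
points into $\mathscr D$ on the top segment, where $Q>0$, and on the right side,
where $(A-1)X<0$. So the orbit stays in $\mathscr D$. An equilibrium with $\eta>0$
and $X>-1$ satisfies $X(A-\ell-1)=0$. Also $Q+A-1=(\eta-1)(a\eta+1)$. Hence
$\overline{\mathscr D}$ contains exactly four equilibria, all on its boundary:
\begin{itemize}
\item $(\eta_-,0)$ is a source and $(\eta_+,0)$ is a saddle, since the Jacobian
there has trace $2A-\eta Q'$ and determinant $-2\eta Q'(\ell+1-A)/\ell$;
\item $(0,-1)$ is a saddle, with stable manifold $\eta=0$ and unstable manifold in
$X=-1$;
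\item $(1,-1)$ is a sink, with eigenvalues $-(1+a)$ and $-2(1+a)$.
\end{itemize}
There is no periodic orbit, because it would enclose an equilibrium. By the
Poincar\'e--Bendixson theorem, the $\omega$-limit set of our orbit contains an
equilibrium, and it cannot contain the source. The only stable separatrices in
$\overline{\mathscr D}$ are the side $\eta=0$ and the graph of $X^1$, and our orbit
lies on neither. So if the limit set contains a saddle, it also contains a stable
and an unstable separatrix of that saddle. For $(\eta_+,0)$ this is impossible,
since the graph of $X^1$ issues from the source. For $(0,-1)$ the unstable
separatrix ends at the sink. In every case the limit set contains the sink, so the
orbit converges to $(1,-1)$. Thus $r\to\infty$ along the orbit, and $V>W>0$ on
$(r_s,\infty)$.

Finally let $\varpi=W/V$. Then $r\eta'=\eta B$ and $r\varpi'=\varpi z$, with
$N=Q/(\varpi^2-1)$. At $(\eta,\varpi)=(1,0)$ this system has linear part
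$-(1+a)\mathbb I_2$. By Poincar\'e's linearization theorem, $\eta-1$ and $\varpi$
are analytic functions of $r^{-1-a}$ vanishing at $r=\infty$. Since
$z=-(1+a)+O(r^{-1-a})$, we also have $\varpi\simeq r^{-1-a}$. The formulas
$U=r(1/\eta-1)$ and $W=r\varpi/\eta$ now give property (1) of Definition
\ref{adm}. \qed

\section{Linearization}

From now on $(U,W)$ is a fixed admissible profile satisfying \eqref{sub}. We put
$\mathbf n=y/r$ and sum over repeated spatial indices. System \eqref{Z} can be
written as
\begin{equation}\label{symm}
\partial_0Z=\mathcal E+\cV,\qquad\cV=(0,\cV_1,\cV_2),\qquad
\cA_0\mathcal E=-\cA_j\partial_jZ-\mathcal H(s,y,Z),
\end{equation}
with the symmetric matrices
\[
\cA_0=\operatorname{diag}\big(1,e^{-q}\mathbb I_3,c_v(\theta)\big),\qquad
\cA_j=(\su+\sfc v)_j\cA_0+\sfc\,\mathcal I_j,\qquad
\mathcal I_j(p,v,q)=(v_j,(p+q)e_j,v_j).
\]
Let $\cA_0^\flat,\cA_j^\flat,\mathcal H^\flat$ be the same expressions with
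$\chi\equiv1$ and $c_v\equiv\ell/2$. They do not depend on $s$. By \eqref{prof},
$\mathcal H^\flat\in\cO(\jy^{-1})$ and $\mathcal H^\flat(y,0)=0$. Let
$\bar\cA_j=\cA_j^\flat(y,0)$ for $0\le j\le3$, and define
\[
\mathcal MZ=\bar\cA_j\partial_jZ+\partial_Z\mathcal H^\flat(y,0)Z,\qquad
\cL=-y\cdot\nabla-\bar\cA_0^{-1}\mathcal M .
\]
Thus $\bar\cA_0=\operatorname{diag}(1,\mathbb I_3,\ell/2)$ and
\[
\cL=-\mathcal P_j\partial_j+\cO(\jy^{-1}),\qquad
\mathcal P_j=V\mathbf n_j+W\mathcal J_j,\qquad
\mathcal J_j=\gamma^{-1/2}\bar\cA_0^{-1}\mathcal I_j .
\]
In this section, dot products and lengths of $Z$ and its derivatives are taken
with respect to $\bar\cA_0$. Then $\mathbf n_j\mathcal J_j$ is self-adjoint, with
eigenvalues $0$ and $\pm1$.

\begin{lemma}\label{weight}
There is a smooth radial weight $\phi\simeq\jy$ such that $\psi=\phi'/\phi$ equals
$1/(1+r)$ for large $r$ and
\[
\mathfrak g:=V'-\psi V-|W'-\psi W|\ge c_0\jy^{-1}\qquad\text{for some }c_0>0 .
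\]
\end{lemma}

\begin{proof}
The choice $\psi=W'/W$ gives $\mathfrak g=W(V/W)'$, which is positive on an interval
$[0,r_s+2d]$. The choice $\psi=1/(1+r)$ gives $\mathfrak g=1/(1+r)+O(r^{-1-a})$,
which is at least $1/(2+2r)$ for $r\ge r_1$, if $r_1$ is large. On
$[r_s+d,r_1+1]$ we have $V>W$, so a sufficiently negative constant $\psi$ gives
$\mathfrak g>0$. As $\mathfrak g$ is concave in $\psi$, the three choices can be
joined by a partition of unity. Put $\phi=\exp\int_0^r\psi$.
\end{proof}

By Lemma \ref{sob}, an equivalent inner product on $H^k_\iota$ is
\[
[Z,\tilde Z]_{k,\iota}=\int\big(Z\cdot\tilde Z+\phi^{2k}\nabla^kZ\cdot
\nabla^k\tilde Z\big)\jy^{-2\iota-3}\,\mathrm dy .
\]

\begin{lemma}\label{lin}
There is $k_0\ge2$ such that, for $k\ge k_0$, $\iota\in\{0,\frac12\}$ and all
radial Schwartz functions $Z$,
\[
[\cL Z,Z]_{k,\iota}\le-\iota\,[Z,Z]_{k,\iota}+C_k\|Z\|_{0,\iota+1/2}^2 .
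\]
\end{lemma}

\begin{proof}
Let $w=\phi^{2k}\jy^{-2\iota-3}$ and $G=\nabla^{k-1}Z$. Since
$\mathcal P_j=y_j+\cO(\jy^{-a})$,
\[
\frac1{2w}\partial_j(w\mathcal P_j)=k\psi\,\mathbf n_j\mathcal P_j-\iota+O(\jy^{-1}),
\]
with a remainder independent of $k$. The Leibniz rule and integration by parts give
\begin{equation}\label{lin1}
[\cL Z,Z]_{k,\iota}\le-\iota[Z,Z]_{k,\iota}
+\int w\big(C_0\jy^{-1}|\nabla G|^2-k\,\mathcal Q(\nabla G)\big)
+C_k\|Z\|_{k,\iota+1/2}\|Z\|_{k-1,\iota+1/2},
\end{equation}
where $C_0$ does not depend on $k$ and
\[
\mathcal Q(\nabla G)=(\partial_i\mathcal P_j)\partial_jG\cdot\partial_iG
-\psi\,\mathbf n_j\mathcal P_j\,\partial_iG\cdot\partial_iG .
\]
On tensors of the form $\mathbf n\otimes G'$, this form is given by the matrix
$V'-\psi V+(W'-\psi W)\mathbf n_j\mathcal J_j$, whose least eigenvalue is
$\mathfrak g$. Next, the form $\mathcal Q-\mathfrak g|\cdot|^2$ has norm at most
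$Cr\jy^{-2}$. Indeed, near the origin both $\mathcal Q$ and $\mathfrak g|\cdot|^2$
equal $V'(0)|\cdot|^2+O(r)$, and at infinity both are $O(1/r)$. Finally, $G$ is
equivariant under rotations, so its tangential derivatives are bounded by
$C_k|G|/r$. These three facts yield
\[
\mathcal Q(\nabla G)\ge\mathfrak g|\nabla G|^2-C_k\jy^{-2}|G||\nabla G| .
\]
The error is absorbed in the last term of \eqref{lin1}. If $kc_0\ge C_0+1$, what
remains of the integral in \eqref{lin1} is at most
$-c_k\|\nabla_*^kZ\|^2_{0,\iota+1/2}$, with $c_k>0$. The interpolation inequality of
Lemma \ref{sob} finishes the proof.
\end{proof}

Fix $k\ge\max\{k_0+2,10\}$, and let $\mathcal X$ be the space of radial elements of
$H^{k-2}_{1/2}$. The system $\partial_sZ=\cL Z$ is symmetric hyperbolic, with smooth
coefficients of at most linear growth. Its flow therefore preserves radial
$C_c^\infty$ functions. By Lemma \ref{lin} the flow extends to a $C_0$-semigroup on
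$\mathcal X$, and these functions form a core for the generator. The form
$C_{k-2}\|Z\|_{0,1}^2$ is represented on $\mathcal X$ by an operator $\mathcal K$,
which is compact by Lemma \ref{sob}. Lemma \ref{lin} says that
$\cL-\mathcal K+\frac12$ is dissipative. Hence Lemma \ref{semi} applies, and we fix
the resulting $\Pi$ and $\varepsilon_1$.

\section{Uniform a priori estimates}

All constants below are independent of $s_0$, and depend on $\hat\theta$ only
through \eqref{far}. Put
\[
\varepsilon=\min\big\{\tfrac12,\ \varepsilon_0,\ 2a\varepsilon_0,\
(\ell+1-2\nu)a-1\big\}>0,\qquad\fe=e^{-\varepsilon s}\jy^{-\varepsilon}.
\]
We call a function of $(s,y,Z)$ \emph{small} if it has the form
$\cO(\jy^{-1})Z+\cO(\fe)$.

\subsection{The coefficients}

\begin{lemma}\label{coef}
The following hold.
\begin{enumerate}
\item $\cA_0^{\pm1},\cA_j\in\cO(1)$, and $\jy^{-1}(\cA_j-\bar\cA_j)$ is small for
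$0\le j\le3$. Moreover $\cA_0\mathcal E=-\mathcal MZ+\mathcal R$, where
\[
\mathcal R=-\sum_{j=1}^3(\cA_j-\bar\cA_j)\partial_jZ+(\text{small})\,Z+\cO(\fe).
\]
\item Let $Z'=(v,q)$ and $\sd=e^{(1-a)s}\mu(\bar\theta)/\bar\rho$. Then
$\sd\in\cO(\sd)$, $\sd\le C\fe\jy^2$, and
\[
(\cV_1,\cV_2)=\sd\,\big(\mathcal D\Delta Z'+\jy^{-2}\mathcal W\big).
\]
Here $\mathcal D\in\cO(1)$ is diagonal and uniformly positive for bounded $Z$, and
$\mathcal W$ is a polynomial of degree two in $\nabla_*Z'$ with coefficients in
$\cO(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Definition \ref{adm} and \eqref{far}, we have $\sfc,\su/\sfc\in\cO(1)$ and
$\nabla\log\bar\theta\in\cO(\jy^{-1})$. For $|x|\le1$ the Euler equations give
$\omega=-\dv\su/\ell$ and $\mathsf f=-(\ell+2)\nabla\sfc$. For $1\le|x|\le2$, all
$x$-derivatives of $u_E$ and $\log\theta_E$ are bounded uniformly in $t$, and by the
Euler equations so are those of their time derivatives. For $|x|\ge2$ we have
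$\omega=0$ and $\mathsf f=0$. Hence
\begin{equation}\label{c1}
\omega,\ \mathsf f,\ \partial_0\log\bar\theta,\ \mathcal H\in\cO(\jy^{-1}).
\end{equation}

Let $\varrho=e^{-s}\jy$. Since $\varepsilon\le\frac12$,
\begin{equation}\label{c2}
\jy^{-1}\varrho^\varepsilon\le\fe\quad\text{everywhere},\qquad
\jy^{-1}\le e^{-s}\varrho^{-\varepsilon}\le\fe\quad\text{for }|x|\ge1 .
\end{equation}
For $|x|\le1$ we have $\varrho\le2$ and $\bar\theta\simeq\varrho^{-2a}$, so
$c_v(\theta)-\ell/2\in\cO(\varrho^\varepsilon)$ there by \eqref{H}. With \eqref{c2}
this gives
\begin{equation}\label{c3}
\jy^{-1}\big(c_v(\theta)-\ell/2\big)\in\cO(\fe)\quad\text{on }\mathbb R^3 .
\end{equation}
The cut-off acts only where $|x|\ge1$. So \eqref{c1}--\eqref{c3} show that
$\jy^{-1}(\cA_j-\cA_j^\flat)$ and $\mathcal H-\mathcal H^\flat$ belong to $\cO(\fe)$.
Taylor expansion of $\cA_j^\flat$ and $\mathcal H^\flat$ at $Z=0$ proves (1).

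For (2), insert $u=\bar\theta^{1/2}(\su/\sfc+v)$ and $\theta=\bar\theta e^q$ in
\eqref{V}. A radial field is a gradient, so $\nabla\dv v=\Delta v$. By \eqref{H},
the quotients of $\mu(\theta),\lambda(\theta),\kappa(\theta)$ by $\mu(\bar\theta)$
are in $\cO(1)$, and $\sd\in\cO(\sd)$. This gives the stated form. The diagonal
entries of $\mathcal D$ are
\[
e^{-p}\frac{(2\mu+\lambda)(\theta)}{\mu(\bar\theta)}\qquad\text{and}\qquad
e^{-p}\frac{\kappa(\theta)}{c_v(\theta)\mu(\bar\theta)} .
\]
Finally $\sd\jy^{-2}=e^{-(1+a)s}\varrho^{-2}\mu(\bar\theta)/\bar\rho$. For $|x|\le1$
this is at most $C\jy^{-1-a}\varrho^{(\ell+1-2\nu)a-1}$. For $|x|\ge1$ it is at most
$Ce^{-s}\varrho^{-\varepsilon_0}$, by \eqref{far}. In both cases \eqref{c2} bounds
it by $C\fe$.
\end{proof}

\subsection{The nonlinear estimates}
Let $w_i=\phi^{2i}\jy^{-3}$. Using Euclidean dot products, define
\[
E=\sum_{i\in\{0,k\}}\int w_i\,\cA_0\nabla^iZ\cdot\nabla^iZ,\qquad
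\mathcal F=\partial_sZ-\cL Z,\qquad\fn=\|Z\|_{\mathcal X}+e^{-\varepsilon s}.
\]

\begin{lemma}\label{nonlin}
Let $Z$ be a smooth radial solution of \eqref{Z}, of Schwartz class in $y$, with
$\|Z\|_{k,0}\le1$. Then $E\simeq\|Z\|_{k,0}^2$, and
\begin{equation}\label{est}
\|\mathcal F\|_{\mathcal X}\le C\big(\|Z\|_{k,0}\|Z\|_{\mathcal X}
+e^{-\varepsilon s}\big),\qquad\frac{\mathrm dE}{\mathrm ds}\le C\fn .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{sob},
\begin{equation}\label{pt}
|\nabla_*^jZ|\le C\quad(j\le k-2),\qquad
\jy^{-1}|\nabla_*^jZ|\le C\fn\quad(j\le k-4).
\end{equation}
In particular $E\simeq\|Z\|_{k,0}^2$, and multiplication by a coefficient in
$\cO(1)$ is bounded on $H^{k-2}_{1/2}$. Note also that
$\jy^{-\varepsilon}\in H^k_0$. By \eqref{symm} and Lemma \ref{coef},
\[
\mathcal F=\cA_0^{-1}\mathcal R+(\bar\cA_0^{-1}-\cA_0^{-1})\mathcal MZ+\cV
=(\text{small})\,(Z,\nabla_*Z)+\cO(\fe)+\cV .
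\]
Lemma \ref{coef}(2) gives $\|\cV\|_{k-2,0}\le Ce^{-\varepsilon s}$. The product
estimate of Lemma \ref{sob} then gives the first bound in \eqref{est}.

For the second bound, let $h_i=w_i^{-1}\dv(yw_i)-2i$, which is $O(\jy^{-1})$ by Lemma
\ref{weight}. Since
$\partial_s\nabla^iZ=\nabla^i\partial_0Z-y\cdot\nabla\nabla^iZ-i\nabla^iZ$,
\[
\frac12\frac{\mathrm dE}{\mathrm ds}=\sum_{i\in\{0,k\}}\int w_i
\Big(\cA_0\nabla^i\partial_0Z+\tfrac12(\partial_0\cA_0+h_i\cA_0)\nabla^iZ\Big)
\cdot\nabla^iZ .
\]
In the same way, $[\cL Z,Z]_{k,0}=\sum_i\int w_i(-\nabla^i\mathcal MZ
+\frac12h_i\bar\cA_0\nabla^iZ)\cdot\nabla^iZ$. Subtracting, we obtain
\[
\frac12\frac{\mathrm dE}{\mathrm ds}=[\cL Z,Z]_{k,0}
+\sum_{i\in\{0,k\}}(I^i_1+I^i_2+I^i_3),
\]
where
\begin{align*}
I^i_1&=\frac12\int w_i\big(\partial_0\cA_0+h_i(\cA_0-\bar\cA_0)\big)
\nabla^iZ\cdot\nabla^iZ,\\
I^i_2&=\int w_i\big(\nabla^i\mathcal R-[\nabla^i,\cA_0]\mathcal E\big)\cdot\nabla^iZ,
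\qquad I^i_3=\int w_i\,\cA_0\nabla^i\cV\cdot\nabla^iZ .
\end{align*}
Lemma \ref{lin} gives $[\cL Z,Z]_{k,0}\le C\|Z\|_{0,1/2}^2\le C\fn$.

\emph{Estimate of $I_1^i$.}
By \eqref{symm}, Lemma \ref{coef} and \eqref{pt}, $|\partial_0Z|\le C\fn$. Also
$\partial_0c_v(\theta)=\theta c_v'(\theta)(\partial_0q+\partial_0\log\bar\theta)$, and
$|\theta c_v'(\theta)\partial_0\log\bar\theta|\le C\fe$ by \eqref{c1} and \eqref{c3}.
Thus the matrix in $I_1^i$ is bounded by $C\fn$, and $I_1^i\le C\fn$.

\emph{Estimate of $I_2^i$.}
The term $-(\cA_j-\bar\cA_j)\partial_j\nabla^iZ$ of $\nabla^i\mathcal R$ is integrated
by parts. It contributes at most $C\fn$, because the matrices are symmetric and
$|\partial_j(w_i(\cA_j-\bar\cA_j))|\le C\fn w_i$. For the other terms we use that
$\bar\cA_0$ is constant and $\mathcal E=\cO(\jy^{-1})(Z,\nabla_*Z)+\cO(\fe)$. After
multiplication by $\jy^i$, each of these terms is a product of factors $\nabla_*^jZ$
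with $j\le k$ and total order at most $k+1$. Either its coefficient is in $\cO(\fe)$,
or its coefficient is in $\cO(\jy^{-1})$ and there are at least two factors. Since
$k\ge10$, all factors but one have order at most $k/2+1\le k-4$. By \eqref{pt}, each
term is bounded by $C\fn$ in $H^0_0$. Hence $I_2^i\le C\fn$.

\emph{Estimate of $I_3^i$.}
The bound on $\cV$ above gives $I_3^0\le Ce^{-\varepsilon s}$. In $I_3^k$ we integrate
the term $\sd\,\mathcal D\Delta\nabla^kZ'$ by parts once. The other terms have total
order at most $k+2$, with at most $k$ derivatives on $p$ and at most $k+1$ on any
factor $Z'$. Again all factors but one are bounded by \eqref{pt}. As $\cA_0$ and
$\mathcal D$ are diagonal and positive,
\[
I_3^k\le\int\sd\jy^{-5}\Big(-c|\nabla_*^{k+1}Z'|^2
+C\Big(|\nabla_*^{k+1}Z'|+1+\sum_{j\le k}|\nabla_*^jZ|\Big)|\nabla_*^kZ|\Big).
\]
Young's inequality and $\sd\jy^{-2}\le C\fe$ give $I_3^k\le Ce^{-\varepsilon s}$.
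\end{proof}

\section{Implosion in Theorems \ref{th1} and \ref{th2}}

\subsection{Implosion without vacuum}

\begin{proof}[Proof of Theorem \ref{thZ}]
Let $\varsigma=\frac12\min\{\varepsilon,\varepsilon_1\}$, and let $\mathcal X_u$ be the
range of $\Pi$. By Lemma \ref{semi}, $\mathcal X_u$ has a Euclidean structure in which
$\langle\cL\xi,\xi\rangle\ge-\frac\varsigma2|\xi|^2$. Radial $C_c^\infty$ functions are
dense in $\mathcal X$. So there is a linear map $\mathcal T$ from $\mathcal X_u$ to such
functions with $\Pi\mathcal T\xi=\xi$. Let $\mathcal Y$ be its range. For $|\xi|\le1$,
Lemma \ref{lwp} gives a local solution of \eqref{Z} with
\[
Z(s_0)=e^{-\varsigma s_0}\mathcal T\xi .
\]
Put $\Xi(s)=e^{\varsigma s}\Pi Z(s)$. We claim that there are $C_1,C_2$ such that, for
large $s_0$ and as long as $|\Xi|\le2$,
\begin{equation}\label{boot}
\|Z\|_{\mathcal X}\le C_1e^{-\varsigma s},\qquad
\|Z\|_{k,0}^2\le C_2e^{-\varsigma s_0}.
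\end{equation}
Assume these bounds with $2C_1,2C_2$ on an interval $[s_0,s_1]$. If $s_0$ is large in
terms of $C_1,C_2$, then $\|Z\|_{k,0}\le1$ there, and \eqref{est} gives
\begin{equation}\label{Fsmall}
\|\mathcal F\|_{\mathcal X}\le e^{-\varsigma s_0/4}e^{-\varsigma s}.
\end{equation}
By Duhamel's formula and $\varepsilon_1\ge2\varsigma$, we get
$\|(1-\Pi)Z\|_{\mathcal X}\le Ce^{-\varsigma s}$, with $C$ independent of $C_1,C_2$.
Together with $|\Xi|\le2$, this fixes $C_1$ and proves the first bound. Integrating
$\mathrm dE/\mathrm ds\le C(C_1+1)e^{-\varsigma s}$ then fixes $C_2$ and proves the
second. The claim follows by continuity. By \eqref{pt} and Lemma \ref{lwp}, the
solution continues as long as $|\Xi|\le2$.

When $|\Xi|=1$, \eqref{Fsmall} gives
\[
\frac12\frac{\mathrm d}{\mathrm ds}|\Xi|^2
=\langle(\cL+\varsigma)\Xi+e^{\varsigma s}\Pi\mathcal F,\Xi\rangle
\ge\frac\varsigma2-Ce^{-\varsigma s_0/4}>0 .
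\]
Suppose that for every $\xi$ in the closed unit ball, $\Xi$ reaches the unit sphere at
a finite first time $s(\xi)$. The crossing is transversal, so $s(\xi)$ is continuous.
Then $\xi\mapsto\Xi(s(\xi))$ is a retraction of the ball onto its boundary, which is
impossible. Hence for some $\xi$ we have $|\Xi|<1$ for all $s\ge s_0$. (If
$\mathcal X_u=\{0\}$, take $\xi=0$.) For this $\xi$, \eqref{boot} gives \eqref{bounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Condition \eqref{range} means $\ell>3$ and $(\ell+1-2\nu)a_*>1$. So all but finitely
many of the profiles in Theorem \ref{thprof} satisfy \eqref{sub}. Fix one, and apply
Theorem \ref{thZ} with $\hat\theta\equiv\theta_\infty$ and
$\rho_*=\rho_\infty\theta_\infty^{-\ell/2}$. Then \eqref{unk} is a smooth solution of
\eqref{NS} on $[0,T)$, where $T=e^{-(1+a)s_0}/(1+a)$, and its data have the required
form. By \eqref{bounds},
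\begin{equation}\label{sup}
|Z(s)|_\infty\le Ce^{-\varsigma s_0/2}\qquad(s\ge s_0).
\end{equation}
Hence $\rho\simeq\bar\rho$, $\theta\simeq\bar\theta$ and $|u|\le C\bar\theta^{1/2}$. For
$|x|\le1$,
\[
\bar\theta\simeq(e^{-s}\jy)^{-2a}\simeq\big((T-t)^{\frac1{1+a}}+|x|\big)^{-2a},
\]
and $\bar\theta$ is bounded for $|x|\ge1$. Finally $U\not\equiv0$, since
$U'(0)=-\ell a/3$. Evaluating $u$ at a fixed $y$ with $U(|y|)\ne0$ and using
\eqref{sup}, we get $|u(t)|_\infty\simeq e^{as}$ if $s_0$ is large. So the solution
implodes at time $T$ with exponent $a$.
\end{proof}

\subsection{Passage to far-field vacuum}

\begin{proof}[Proof of Theorem \ref{th2}]
Fix a profile as above. Let $h$ be smooth and nondecreasing on $[0,\infty)$, with
$h(\tau)=\tau$ for $\tau\le1$ and $h(\tau)=2$ for $\tau\ge3$. For $J\ge1$ put
\[
\hat\theta_J(x)=\big(J\,h(\langle x\rangle/J)\big)^{-2m/\ell}.
\]
Since $\delta=2\nu/\ell<1$, we have
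$\mu(\hat\theta_J)\hat\theta_J^{-\ell/2}\le C\langle x\rangle^{m(1-\delta)}$. Thus
\eqref{far} holds uniformly in $J$, with $\varepsilon_0=2-m(1-\delta)>0$. Choose
$\rho_*$ so that the constant entropy of $(\bar\rho,\bar\theta)$ equals $\bar S$.

Theorem \ref{thZ} gives solutions $Z_J$ on a common interval $[s_0,\infty)$. They
satisfy \eqref{bounds} uniformly, and their data lie in a bounded subset of
$\mathcal Y$. On compact sets, $Z_J$ is bounded in $C^{k-2}_y$, and by \eqref{Z},
$\partial_sZ_J$ is bounded in $C^{k-4}_y$. So a subsequence converges locally
uniformly, together with its $y$-derivatives of order at most $k-3$. The limit $Z$ is a
classical solution of \eqref{Z} with $\hat\theta=\langle x\rangle^{-2m/\ell}$. Its data
lie in $\mathcal Y$, and it satisfies \eqref{bounds} by lower semicontinuity.

In particular \eqref{sup} holds. As before, the solution \eqref{unk} implodes at time
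$T$, and $\rho\simeq|x|^{-m}$ for $|x|\ge1$. Its entropy satisfies
\[
S-\bar S=c_v\big(q-(\gamma-1)p\big),
\]
which is at most $\epsilon$ in modulus if $s_0$ is large. Since $Z(s)\in H^k_0$ tends
to zero at infinity, $(\rho,u,S)\to(0,0,\bar S)$ as $|x|\to\infty$.
\end{proof}

\end{document}
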